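\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cd}{\cdot}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tb}{\tilde b}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\subjclass[2020]{35Q35, 76W05, 35B40}
\keywords{MHD equations, global solution, magnetic relaxation, decay estimate}

\begin{document}
\title[Magnetic relaxation without a background field]{Global solutions and magnetic relaxation for the 2D non-resistive MHD equations without a background field}
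\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The global theory of the Cauchy problem for the viscous, non-resistive MHD equations rests on a magnetic field that stays away from zero. We treat fields on $\R^2$ that have a null point and tend to zero at infinity. We prove that every circular field with a single nondegenerate null and with decay $|x|^{-m}$, $m\ge1$, is nonlinearly stable, whatever its amplitude. No symmetry or admissibility condition is imposed on the perturbation. For $m>1$ this gives open sets, in a weighted topology, of finite-energy data with global smooth solutions, and these data may be arbitrarily large or arbitrarily small. The magnetic flux converges, up to translation, to the radial rearrangement of its initial value. The rate in the energy norm is $t^{-1/2}$, and this exponent is optimal.
\end{abstract}

\maketitle

\section{Introduction}

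We study the Cauchy problem for the two-dimensional viscous incompressible MHD equations with zero resistivity,
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
\p_tu+u\cd\na u-\De u+\na p=B\cd\na B,\qquad (t,x)\in\R^+\times\R^2,\\
\p_tB+u\cd\na B=B\cd\na u,\\
\dv u=\dv B=0,\qquad (u,B)|_{t=0}=(u_0,B_0).
\end{array}\right.
\end{equation}
Here $u$ is the velocity, $p$ is the total pressure and $B=\na^\perp\psi$ is the magnetic field. The flux function $\psi$ is transported by the fluid, and only viscosity removes energy. Moffatt \cite{Mo} proposed that $B$ should therefore relax to an equilibrium selected by the topology of $B_0$. Smooth solutions exist for a short time \cite{FMRR}. It is not known whether they are global, even for small data.

Almost all global results concern perturbations of the constant field $e_1$. They begin with Lin, Xu and Zhang \cite{LXZ}, who needed an admissibility condition on the data. Ren, Wu, Xiang and Zhang \cite{RWXZ} removed it and proved algebraic decay, in agreement with the computations of Califano and Chiuderi \cite{CC}. See also \cite{Zh}, and \cite{AZ,DZ} in three dimensions. Wan \cite{Wan} sharpened the $L^2$ rates to $t^{-1/2}$ for the velocity and $t^{-1/4}$ for the magnetic perturbation, and found the rates in $L^\infty$. Recently Cai, Han and Zhao \cite{CHZ} reached the shear fields $(\xi(x_2),0)$ on $\mathbb T\times\R$ and $\mathbb T^2$, under the assumption $\inf\xi>0$. For Moffatt's model with Darcy's law, constant and shear fields are treated in \cite{BFV,MN}.

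In these works the damping comes from a field whose strength is bounded below. On $\R^2$ such a field has infinite energy. Without it, global solutions are known only in special families. One example is Lei's class of axisymmetric solutions in $\R^3$ \cite{Lei}. Another is due to Ciampa and Luc\`a \cite{CL}, who construct solutions on a stable manifold of each small equilibrium on $\mathbb T^3$ and point out that the stability of these equilibria is open.

Our aim is to obtain stability and relaxation on $\R^2$ with no background field. We consider the circular equilibria
\begin{equation}\label{eq}
u=0,\qquad B_*(x)=\Omega(x)\,x^\perp ,
\end{equation}
where $\Omega$ is smooth and radial and, for some real number $m\ge1$,
\begin{equation}\label{A}
\Omega\ge C_0^{-1}\jx^{-m-1},\qquad |\na^n\Omega|\le C_n\jx^{-m-1-n}\quad(n\ge0).
\end{equation}
Thus $B_*$ vanishes at the origin and decays like $|x|^{-m}$. It has finite energy exactly when $m>1$. We use the norms
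$$
\|f\|_{n,s}=\sum_{i\le n}\|\jx^{s+i}\na^if\|_{L^2},\qquad
|f|_{n,s}=\sum_{i\le n}\|\jx^{s+i}\na^if\|_{L^\infty},
$$
and write $H^n_s$ for the space defined by the first one. Our main results are the following.

\begin{thm}\label{t1}
Assume \eqref{A}. There are an integer $N$ and constants $\mu,\ep_0>0$ with the following property. If $\dv u_0=\dv B_0=0$ and
\begin{equation}\label{data}
\ep:=\|u_0\|_{N,0}+\|u_0\|_{\dot H^{-1}}+\|B_0-B_*\|_{N,m}<\ep_0,
\end{equation}
then \eqref{mhd} has a unique global solution with $(u,B-B_*)\in C([0,\infty);H^N)$. There are a $C^1$ curve $c(t)$ in $\R^2$ and a circular field $B_\infty$ such that
\begin{gather}
\|u(t)\|_{L^2}+\|B(t,\cd+c(t))-B_\infty\|_{L^2}\lesssim\ep\jt^{-\frac12},\qquad
\|\na u(t)\|_{L^2}\lesssim\ep\jt^{-1},\label{r1}\\
\|B(t,\cd+c(t))-B_\infty\|_{W^{2,\infty}}\lesssim\ep\jt^{-\frac12-\mu},\qquad
\|\na u(t)\|_{L^\infty}\lesssim\ep\jt^{-1-\mu}.\label{r2}
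\end{gather}
If $B_0=\na^\perp\psi_0$, then $B_\infty=\na^\perp\psi_\infty$, where $\psi_\infty$ is the radially increasing rearrangement of $\psi_0$.
\end{thm}

\begin{thm}\label{t2}
For a residual set of data in the ball \eqref{data}, and for every $\alpha>0$,
$$\limsup_{t\to\infty}\ t^{\frac12+\alpha}\big(\|u(t)\|_{L^2}+\|B(t,\cd+c(t))-B_\infty\|_{L^2}\big)=\infty .$$
\end{thm}

\begin{rem}
(1) The amplitude of $B_*$ is arbitrary. For instance, Theorem \ref{t1} applies to $\lambda x^\perp/(1+|x|^2)^2$ for every $\lambda>0$. As far as we know, these are the first nonzero finite-energy equilibria of \eqref{mhd} on $\R^2$ near which all smooth localized perturbations are shown to have global solutions.

(2) The case $m=1$ contains the Bennett pinch $x^\perp/(1+|x|^2)$ and the field of any positive radial Schwartz current $J_*$. Suppose that $J_0$ is close to $J_*$ in the Schwartz topology. After translating $J_*$ and multiplying it by a constant near $1$, the moments of $J_0-J_*$ of order zero and one vanish. Then $B_0-B_*=O(|x|^{-3})$ is small in $H^N_1$. Our constants depend only on those in \eqref{A}. Hence, with $u_0=0$ say, the Schwartz currents that give global solutions form a set with nonempty interior, and this interior accumulates at zero.

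(3) Since $\na u\in L^1(\R^+;L^\infty)$, the flow map is bi-Lipschitz uniformly in time. The current converges uniformly, so no current sheet forms.
\end{rem}

\begin{rem}
We do not settle the regularity problem for general small data. The radius $\ep_0$ depends on $B_*$, and \eqref{A} excludes fields with several nulls and fields of compact support.
\end{rem}

We now comment on the proof. As in \cite{Wan}, it combines an integral representation with an energy estimate driven by integrable low norms. The linearized operator, however, has variable coefficients, and its damping degenerates at infinity. At time $t$ only the region $|x|\lesssim t^{1/(2m)}$ has relaxed, and neither $\|\na u\|_{L^2}$ nor the squared $L^2$ norm of the magnetic perturbation has an integrable decay rate. Three observations deal with this.

First, the linearized flow is a \emph{bounded} analytic semigroup in the energy norm, even for a strong field. The reason is that viscosity controls inertia inside a large disc, while the magnetic tension is weak outside it (Lemma \ref{key}). Second, the missing decay is recovered in norms with a small negative spatial weight. Products in the spaces $H^n_s$ gain a full power of $\jx$, so these norms suffice for the nonlinear terms. Third, the angular mean of the perturbation does not decay. On $[0,T]$ we therefore linearize around the angular mean of $B(T)$.

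Some ingredients are classical. The quadratic form in Section \ref{s3} is the energy of the diffuse pinch \cite{Ne}. The cross term in Section \ref{s5} is adapted from \cite{RWXZ,Zh}. Playing a growing high norm against decaying low norms is the two-tier method of Guo and Tice \cite{GT}. The identification of the limit as a rearrangement is predicted by \cite{Mo}, and has an analogue for the Stokes-transport system \cite{DGL}.

To state the a priori estimate, fix a radial, non-increasing, nonzero function $\varrho\in C_c^\infty(\mathbb D)$, where $\mathbb D$ is the unit disc. Define the centre $c(t)$ by
\begin{equation}\label{centre}
\int\varrho(x)B(t,x+c(t))\,dx=0 .
\end{equation}
From now on $u$, $B$ and $\psi$ are evaluated at $x+c(t)$. Put $v=u-\dot c$ and $b=B-B_*$. Then
\begin{equation}\label{mov}
\p_tu+v\cd\na u-\De u+\na p=B\cd\na B,\qquad \p_t\psi=-v\cd\na\psi=v\cd B^\perp .
\end{equation}
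Let $\bar b$ be the average of $b$ over rotations, and let $\tb=b-\bar b$. Let $\si\in(0,\frac14]$ be the constant of Lemma \ref{form}, and set
$$\kappa=\frac{\si}{8m},\qquad \mu=\frac{\kappa\si}{4m},\qquad N=2k+1\ge\frac{12}{\mu}.$$
We define
$$
\begin{aligned}
\cN=\cN(T)=\sup_{0\le t\le T}\Big\{&\jt^{-\frac12}\|(u,b)\|_{N,-\si}+\jt^{\frac12}\|(u,\tb)\|_{L^2}+\jt\|\na u\|_{L^2}\\
&+\jt^{1+\mu}\|v\|_{6,-1-\si}+\jt^{\frac12+\kappa}\|\tb\|_{5,-\si}+\|b\|_{5,m-\si}\Big\}.
\end{aligned}
$$

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemmas \ref{local} and \ref{lc}, the solution and its centre exist locally, $\cN(T)$ is continuous, and $\cN(0)\lesssim\ep$. We claim that, whenever $\cN$ is smaller than a fixed constant,
\begin{equation}\label{claim}
\cN\lesssim\ep+\cN^2 .
\end{equation}
This is proved in Section \ref{s6}. By continuity, $\cN\lesssim\ep$ as long as the solution exists. This bounds $\dot c$, and bounds the $H^N$ norm on finite time intervals. So the solution is global.

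By \eqref{mean} below, $\bar B(t)$ has a limit $B_\infty$, with $\|\bar B(t)-B_\infty\|_{4,0}\lesssim\ep^2\jt^{-1/2-\kappa}$. Together with the bound on $\cN$ and Sobolev's inequality, this gives \eqref{r1} and \eqref{r2}.

Finally, \eqref{mov} and \eqref{low} give $\|\p_t\psi\|_{L^\infty}\lesssim\jt^{-1-\mu}$. Hence $\psi(t)$ converges uniformly to a flux function $\psi_\infty$ of $B_\infty$. It is radial, and strictly increasing by \eqref{Lam}. The area of $\{\psi(t)<s\}$ does not depend on $t$, and the area of $\{\psi_\infty<s\}$ is continuous in $s<\sup\psi_\infty$. The two areas are therefore equal.
\end{proof}

The paper is organized as follows. Section \ref{s2} collects inequalities in weighted spaces. Section \ref{s3} derives the integral representation, and Section \ref{s4} proves the linear and nonlinear decay estimates. Section \ref{s5} contains the energy estimate. We prove \eqref{claim} in Section \ref{s6} and Theorem \ref{t2} in Section \ref{s7}. The lemmas of Section \ref{s2} are proved in the Appendix.

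\smallskip
\noindent{\bf Notations.} We write $r=|x|$, $e_r=x/r$, $\jx=(1+r^2)^{1/2}$, $x^\perp=(-x_2,x_1)$, $\na^\perp=(-\p_2,\p_1)$ and $f_\theta=\p_\theta f=x^\perp\cd\na f$. We set $Z^if=\jx^i\na^if$. The $L^2(\R^2)$ norm and inner product are $\|\cd\|$ and $(\cd|\cd)$, and $\mathbb P$ is the Leray projection. Constants in $\lesssim$ and $\approx$ depend only on $m$, $\varrho$ and the constants in \eqref{A}. They never depend on $T$.

\section{Preliminaries}\label{s2}

\begin{lemma}\label{basic}
The following inequalities hold:
\begin{align}
&|f|_{n,s+1}\lesssim\|f\|_{n+2,s},\qquad \|fg\|_{n,s_1+s_2+1}\lesssim\|f\|_{n,s_1}\|g\|_{n,s_2}\quad(n\ge2\text{ in the second}),\label{prod}\\
&\|f\|_{n,s}\lesssim\|f\|_{n_1,s_1}^{1-\vartheta}\|f\|_{n_2,s_2}^{\vartheta}
\quad\text{if } n\le(1-\vartheta)n_1+\vartheta n_2,\ \ s\le(1-\vartheta)s_1+\vartheta s_2,\label{int}\\
&\|f\|_{0,-1-s}\lesssim\|\na f\|_{0,-s}+\|f\|_{L^2(\mathbb D)}\qquad(s>0).\label{hardy}
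\end{align}
Let $P_n=\De^{n/2}$ for even $n$, and $P_n=\na\De^{(n-1)/2}$ for odd $n$. If $\dv f=0$, then
\begin{equation}\label{ell}
\|f\|_{n+1,s}\lesssim\|\jx^{s+n+1}P_n\curl f\|+\|f\|_{0,s}.
\end{equation}
\end{lemma}

\begin{lemma}[Product estimate]\label{tri}
Let $p+q\le n$, $i\le n-q$, $l\le n-p$ and $i+l\le n$. If $s_1+s_2+s_3=s_1'+s_2'+s_3'=s$, then
$$\int\jx^s|Z^if||Z^lg||h|\,dx\lesssim |f|_{p,s_1}\|g\|_{n-p,s_2}\|h\|_{0,s_3}+|g|_{q,s_1'}\|f\|_{n-q,s_2'}\|h\|_{0,s_3'} .$$
\end{lemma}

For a scalar $f$, let $\bar f$ be its mean on circles centred at the origin. For a vector field $w$, let $\bar w(x)$ be the mean of $O^{-1}w(Ox)$ over $O\in SO(2)$. In both cases a tilde denotes the remainder. These projections commute with $\na^\perp$, $\curl$ and $\De$, and are bounded in all our norms. If $\dv w=0$, then $w\cd e_r$ has zero mean on circles, and $\bar w$ is a radial multiple of $x^\perp$.

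On functions with $\bar f=0$, the operator $\p_\theta^{-1}$ is an integral of rotations against a bounded kernel. It is therefore bounded in every rotation-invariant seminorm. With Poincar\'e's inequality on circles we get
\begin{equation}\label{poin}
\|\tilde f\|_{n+1,s-1}\lesssim\|\na\tilde f\|_{n,s}\lesssim\|\na f_\theta\|_{n,s}.
\end{equation}

\begin{lemma}\label{local}
For data as in \eqref{data}, system \eqref{mhd} has a unique maximal solution with $(u,B-B_*)\in C([0,T^*);H^N)$. If $T^*<\infty$, the $H^N$ norm is unbounded. On compact subintervals of $[0,T^*)$ we have
$$(u,B-B_*)\in C_tH^N_{-\si},\qquad \na u\in L^2_tH^N_{-\si},\qquad B-B_*\in C_tH^5_{m-\si}.$$
\end{lemma}

\begin{lemma}\label{lc}
Condition \eqref{centre} defines a $C^1$ curve with $|c(0)|\lesssim\ep$, for as long as $\|b\|_{L^2(\mathbb D)}$ is small. For every $a\in\R^2$ we have $|\dot c-a|\lesssim\|u-a\|_{L^2(\mathbb D)}$. In particular, for $s>0$,
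\begin{equation}\label{v}
\|v\|_{L^\infty}\lesssim\|u\|_{L^\infty},\qquad
\|v\|_{0,-1-s}\lesssim\inf_{a\in\R^2}\|u-a\|_{0,-1-s}\lesssim\min\{\|u\|,\|\na u\|\}.
\end{equation}
Moreover,
\begin{equation}\label{b0}
b(0)=c(0)\cd\na B_*+b',\qquad \|b'\|_{N,m}+\|b(0)\|_{N,m-\si}\lesssim\ep .
\end{equation}
\end{lemma}

Until the end of Section \ref{s6}, we fix $T$, take $0\le t\le T$, and assume that $\cN$ is small. By \eqref{prod} and the inequality $\|u\|_{L^\infty}^2\lesssim\|u\|\|\na u\|_{L^\infty}$,
\begin{equation}\label{low}
\begin{gathered}
|v|_{2,-1}\lesssim\cN\jt^{-1-\mu},\qquad \|u\|_{L^\infty}\lesssim\cN\jt^{-\frac34},\\
|\tb|_{2,0}\lesssim\cN\jt^{-\frac12-\kappa},\qquad |b|_{3,m+1-\si}\lesssim\cN .
\end{gathered}
\end{equation}

\section{The integral representation of solutions}\label{s3}

\subsection{The reference field}
Write $\bar B(T)=\Lambda x^\perp$ and $\beta=r\Lambda$. We have
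$$\Lambda-\Omega=r^{-2}\,\bar b(T)\cd x^\perp=\int_0^1s\,(\curl\bar b)(T,sx)\,ds .$$
We use the first formula for $r\ge1$ and the second for $r\le1$. By \eqref{low}, for small $\cN$,
\begin{equation}\label{Lam}
\tfrac12\Omega\le\Lambda\le2\Omega,\qquad |\Lambda-\Omega|_{2,m+2-\si}\le1 .
\end{equation}
For functions $g$ with $\bar g=0$ and $\Lambda rg_r,\Lambda g_\theta\in L^2$, define
$$Q_s(g)=\int\jx^{-2s}\Lambda^2\big(r^2g_r^2+g_\theta^2-g^2\big)\,dx,\qquad Q=Q_0,$$
and let $Q(g,h)$ be the associated bilinear form. By Wirtinger's inequality $Q\ge0$. Its kernel consists of the functions $a\cd e_r$, $a\in\R^2$, which correspond to translations. We call $g$ \emph{normalized} if $\int\beta g\na\varrho\,dx=0$. Each class modulo the kernel has exactly one normalized element.

For a divergence-free field $w$ with $\na w\in L^2$, put $\cD w=-w\cd e_r$. If $w=\na^\perp\phi$, then $\cD w=\phi_\theta/r$. With $w$ ranging over such fields, define
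$$[g]=\inf\{\|\na w\|:\ \cD w=g\},\qquad [g]_*=\sup\{|Q(g,\cD w)|:\ \|\na w\|\le1\}.$$
Both seminorms vanish on the kernel of $Q$, and $|Q(g,h)|\le[g]_*[h]$.

\begin{lemma}\label{form}
(1) If $g$ is normalized and $0\le s\le1$, then
\begin{equation}\label{coer}
Q_s(g)\approx\int\jx^{-2s}\Lambda^2\big(r^2g_r^2+g_\theta^2+g^2\big)\,dx\approx\|\na(\beta g)\|_{0,-s}^2 .
\end{equation}
(2) There is $\si\in(0,\frac14]$ such that $Q_\si(g)\le2Q(g,\jx^{-2\si}g)$ for all normalized $g$.

\noindent(3) We have $Q(\cD w)\lesssim\|\na w\|_{0,-m}^2$. In particular $Q(g)\lesssim[g]^2$.

\noindent(4) If $\bar\chi=0$, then $[\chi/\beta]\lesssim\|\chi\|_{2,m-1}$.
\end{lemma}

\begin{proof}
We use only $\Lambda\approx\jx^{-m-1}$ and $|\Lambda|_{2,m+1}\lesssim1$, so the constants do not depend on $\si$.

(1) Expand $g$ in a Fourier series in $\theta$. The first equivalence is clear for the modes $|n|\ge2$. Let $f(r)$ be a coefficient with $|n|=1$. Hardy's inequalities on $(0,1)$ and on $(1,\infty)$ give
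$$\int_0^\infty\langle r\rangle^{-2s}\Lambda^2|f-f(1)|^2r\,dr\lesssim\int_0^\infty\langle r\rangle^{-2s}\Lambda^2|f'|^2r^3\,dr,$$
uniformly in $s\in[0,1]$. The normalization says that $\int_0^1\varrho'\beta f\,r\,dr=0$. Since $\varrho'\le0$, it follows that $|f(1)|^2\lesssim\int_0^1|f-f(1)|^2r\,dr$. This proves the first equivalence. The second follows from $|\beta'|\lesssim\Lambda$ and Poincar\'e's inequality on circles.

(2) We have
$$Q(g,\jx^{-2\si}g)=Q_\si(g)+\int\Lambda^2r^2g\,g_r\,\p_r\jx^{-2\si}\,dx\ge(1-C\si)Q_\si(g)$$
by \eqref{coer}. Choose $\si$ with $C\si\le\frac12$.

(3) Let $g=\cD w$. Then $|g_r|\le|\na w|$. On each circle, $\int(g_\theta^2-g^2)\,d\theta$ does not change when a constant vector is subtracted from $w$. By Poincar\'e's inequality it is at most $Cr^2\int|\na w|^2d\theta$. Finally $\Lambda r\lesssim\jx^{-m}$.

(4) The field $w=\na^\perp\p_\theta^{-1}(\chi/\Lambda)$ satisfies $\cD w=\chi/\beta$, and $\|\na w\|\lesssim\|\na^2(\chi/\Lambda)\|\lesssim\|\chi\|_{2,m-1}$.
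\end{proof}

\subsection{The linearized operator}
Let $\cQ$ be the above space of functions modulo the kernel, with the norm $Q^{1/2}$. It is complete by \eqref{coer}. Let $\cH=L^2_{\rm df}\times\cQ$ and $\mathcal V=H^1_{\rm df}\times\cQ$, where ``df'' means divergence-free. On $\mathcal V$ consider the form
$$\mathfrak a\big((u,g),(w,h)\big)=(\na u|\na w)+Q(g,\cD w)-Q(\cD u,h).$$
It is bounded by Lemma \ref{form}(3). After complexification, $\operatorname{Re}\mathfrak a(U,U)=\|\na u\|^2$ for $U=(u,g)$. Thus $\mathfrak a$ is a closed sectorial form with nonnegative real part. The associated operator $\cL$ generates an analytic contraction semigroup $e^{-t\cL}$ on $\cH$; see \cite[Chapters VI and IX]{Ka}. Its adjoint is obtained by conjugating with $(u,g)\mapsto(u,-g)$.

We return to the solution and set
$$g=\tilde\psi/\beta,\qquad U=(u,g),\qquad d=B-\bar B(T)=\tb+\bar b-\bar b(T).$$
By \eqref{centre}, $g$ is normalized. Since $\tb=\na^\perp(\beta g)$, \eqref{coer} gives
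\begin{equation}\label{Qb}
Q_s(g)\approx\|\tb\|_{0,-s}^2\qquad(0\le s\le1).
\end{equation}

The Lorentz force of a circular field is a gradient. Up to a gradient, therefore,
$$B\cd\na B=\ell+d\cd\na d,\qquad \ell=\bar B(T)\cd\na\tb+\tb\cd\na\bar B(T).$$
The current $J$ of $\bar B(T)$ satisfies $J'=\De\beta-\beta/r^2$. Hence
$$\curl\ell=\Lambda\p_\theta\Big(\De-\frac{J'}\beta\Big)(\beta g)=\frac1r\,\p_\theta\Big(\dv(\beta^2\na g)+\Lambda^2g\Big).$$
For $w=\na^\perp\phi$ with $\phi\in C_c^\infty$, integration by parts now gives
$$(\ell|w)=-(\curl\ell|\phi)=-Q(g,\cD w).$$
There is no contribution from the origin, where $g$ and $\cD w$ are bounded and $\beta^2\na g=O(r)$.

Next, $v\cd\bar B(T)^\perp=\beta\,\cD v$, and $\cD v=\cD u$ in $\cQ$. So \eqref{mov} reads $\p_tU+\cL U=(F,G)$, where
$$F=\mathbb P(d\cd\na d-v\cd\na u),\qquad G=\widetilde{(v\cd d^\perp)}/\beta .$$
We obtain the representation
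\begin{equation}\label{duh}
U(t)=e^{-t\cL}U(0)+\int_0^te^{-(t-\tau)\cL}(F,G)(\tau)\,d\tau .
\end{equation}

\section{Decay estimates and nonlinear estimates}\label{s4}

In the first two subsections $U=(u,g)$ denotes a general element of $\cH$.

\subsection{Decay estimate I}
\begin{lemma}\label{key}
If $U$ belongs to the domain of $\cL$, then
\begin{equation}\label{k1}
\|\na u\|+[g]_*\lesssim\|\cL U\|_{\cH}^{\frac12}\|U\|_{\cH}^{\frac12}.
\end{equation}
Moreover, $\|\cL e^{-t\cL}\|_{\cH\to\cH}\lesssim t^{-1}$ for all $t>0$.
\end{lemma}

\begin{proof}
The bound for $\na u$ follows from $\|\na u\|^2=\operatorname{Re}\mathfrak a(U,U)$.

Let $w=\na^\perp\phi$ with $\|\na w\|\le1$, and let $R>0$. Choose an affine function $\phi_R$ such that $\phi-\phi_R$ and its gradient have mean zero on $\{r<2R\}$. Let $\zeta$ be a cutoff equal to $1$ on $\{r\le1\}$ and supported in $\{r<2\}$, and put
$$w_1=\na^\perp\big(\zeta(x/R)(\phi-\phi_R)\big).$$
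By Poincar\'e's inequality, $\|\na w_1\|\lesssim1$ and $\|w_1\|\lesssim R$. Testing $\cL U$ against $(w_1,0)$, we get
$$|Q(g,\cD w_1)|\lesssim\|\na u\|+R\|\cL U\|_{\cH}.$$
The field $w-w_1$ is constant on $\{r\le R\}$. Since $m\ge1$, Lemma \ref{form}(3) gives
$$|Q(g,\cD(w-w_1))|\lesssim\langle R\rangle^{-m}\|U\|_{\cH}\le R^{-1}\|U\|_{\cH}.$$
Optimizing in $R$ proves \eqref{k1}.

Now let $\lambda U+\cL U=\Phi$ with $\operatorname{Re}\lambda>0$. Put $X=\|\Phi\|_{\cH}\|U\|_{\cH}$ and $Y=|\lambda|\|U\|_{\cH}^2$, and take the inner product of the equation with $U$. The real part gives $\|\na u\|^2\le X$. Since $\|\cL U\|_{\cH}\|U\|_{\cH}\le X+Y$, the modulus and \eqref{k1} give
$$Y\le X+\|\na u\|^2+2\|\na u\|[g]_*\lesssim X+X^{\frac12}(X+Y)^{\frac12}.$$
So $Y\lesssim X$, that is, $\|(\lambda+\cL)^{-1}\|\lesssim|\lambda|^{-1}$ in the right half plane. By a Neumann series this bound extends to a fixed larger sector. The Dunford integral over the boundary of that sector gives the last assertion.
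\end{proof}

\subsection{Decay estimate II}
Set $\|U\|_Y=\|u\|+\|u\|_{\dot H^{-1}}+[g]$. By Lemma \ref{form}(3), this norm dominates $\|U\|_{\cH}$.

\begin{prop}\label{lin}
If $U(t)=(u,g)(t)=e^{-t\cL}U_0$, then
\begin{align}
\|\na u(t)\|+[g(t)]_*&\lesssim t^{-\frac12}\|U_0\|_{\cH},\label{l0}\\
\|U(t)\|_{\cH}&\lesssim\jt^{-\frac12}\|U_0\|_Y,\label{l1}\\
\|\na u(t)\|+[g(t)]_*&\lesssim t^{-\frac12}\jt^{-\frac12}\|U_0\|_Y,\label{l2}\\
\inf_{a\in\R^2}\|u(t)-a\|_{0,-m-1}&\lesssim t^{-\frac12}\jt^{-\frac34}\|U_0\|_Y.\label{l3}
\end{align}
\end{prop}

\begin{proof}
Lemma \ref{key} gives \eqref{l0}, and the same estimate holds for the adjoint semigroup. Let $(w,h)=e^{-t\cL^*}\Phi$. Then
$$|(U(t)|\Phi)_{\cH}|\le\|u(0)\|_{\dot H^{-1}}\|\na w\|+[g(0)][h]_*\lesssim t^{-\frac12}\|U_0\|_Y\|\Phi\|_{\cH}.$$
With contractivity this proves \eqref{l1}. Applying \eqref{l0} from time $t/2$ proves \eqref{l2}.

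For $t\le1$, \eqref{l3} follows from \eqref{l2}, \eqref{hardy} and Poincar\'e's inequality. Let $t\ge1$. The second component of $\cL U$ is $-\cD u$, so
$$Q(\cD u(t))^{\frac12}\lesssim t^{-1}\|U(t/2)\|_{\cH}\lesssim t^{-\frac32}\|U_0\|_Y .$$
Choose $a$ so that $h=\cD(u-a)$ is normalized, and write $\tilde u-a=\na^\perp\phi$ with $\bar\phi=0$. Then $\phi_\theta=rh$. By \eqref{poin} and \eqref{coer},
$$\|\tilde u-a\|_{0,-m-1}\lesssim\|\Lambda\na(rh)\|\lesssim Q(\cD u)^{\frac12}.$$
Since $\cD$ vanishes on circular fields, $\bar u$ solves the heat equation. Also $|\bar u|\le r|\na\bar u|$. Therefore
$$\|\bar u\|_{0,-m-1}\le\|\jx^{-1}\|_{L^4}\|\na\bar u\|_{L^4}\lesssim t^{-\frac54}\|u(0)\|_{\dot H^{-1}}.\qedhere$$
\end{proof}

\subsection{Nonlinear decay estimate}
\begin{lemma}\label{non}
We have $\|U(0)\|_Y\lesssim\ep$ and
\begin{align}
\|\bar b(t)-\bar b(T)\|_{4,0}&\lesssim\cN^2\jt^{-\frac12-\kappa},\label{mean}\\
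\|F\|+\|F\|_{\dot H^{-1}}+[G]+\|v\cd d^\perp\|_{2,m-1}&\lesssim\cN^2\jt^{-1-\kappa}.\label{FG}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{b0} and \eqref{poin}, $\tilde\psi(0)=\Omega\,c(0)\cd x+\chi'$ with $\|\chi'\|_{2,m-1}\lesssim\ep$. Thus
$$g(0)=c(0)\cd e_r+\big((\Omega-\Lambda)\,c(0)\cd x+\chi'\big)/\beta .$$
The first term lies in the kernel. By \eqref{Lam} and Lemma \ref{form}(4), $[g(0)]\lesssim\ep$.

The function $v\cd\bar B(t)^\perp$ has zero mean on circles. So \eqref{mov} gives $\p_t\bar b=\na^\perp\overline{v\cd\tb^\perp}$. By \eqref{prod},
$$\|\p_t\bar b\|_{4,0}\lesssim\|v\|_{5,-1-\si}\|\tb\|_{5,-\si}\lesssim\cN^2\jt^{-\frac32-\kappa},$$
and \eqref{mean} follows by integration. Consequently
$$\|d\|_{2,-\si}\lesssim\cN\jt^{-\frac12-\kappa},\qquad \|d\|_{2,m-\si}\lesssim\cN .$$
By \eqref{int} with $\vartheta=\frac1{2m}$, we get $\|d\|_{2,m-1+\si}\lesssim\cN\jt^{-1/(4m)}$. Lemma \ref{form}(4) and \eqref{prod} now give
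$$[G]\lesssim\|v\cd d^\perp\|_{2,m-1}\lesssim\|v\|_{2,-1-\si}\|d\|_{2,m-1+\si}\lesssim\cN^2\jt^{-1-\frac1{4m}}.$$
Both terms in $F$ are in divergence form. By \eqref{prod}, \eqref{v} and \eqref{low},
$$\|F\|+\|F\|_{\dot H^{-1}}\lesssim\|d\|_{2,-\si}^2+\|u\|_{L^\infty}\|u\|_{H^1}\lesssim\cN^2\big(\jt^{-1-2\kappa}+\jt^{-\frac54}\big).\qedhere$$
\end{proof}

Put $\delta=\ep+\cN^2$. We insert Proposition \ref{lin} and Lemma \ref{non} into \eqref{duh} and split the integral at $t/2$. Using also \eqref{Qb} and \eqref{v}, we find
\begin{gather}
\|u\|+\|\tb\|\lesssim\delta\jt^{-\frac12},\qquad \|\bar b\|\lesssim\delta,\label{d1}\\
\|\na u\|+[g]_*\lesssim\delta t^{-1},\qquad \|v\|_{0,-m-1}\lesssim\delta t^{-1-\kappa}\qquad(t\ge1).\label{d2}
\end{gather}
The bound for $\bar b$ comes from \eqref{b0} and \eqref{mean}.

\section{Energy estimate in $H^N_{-\si}$}\label{s5}

In this section we prove
\begin{equation}\label{top}
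\|(u,b)(t)\|_{N,-\si}\lesssim\delta\jt^{\frac12}.
\end{equation}
Here we expand around $B_*$. Write $v=\na^\perp\varphi$, $b=\na^\perp\chi$, $\om=\curl u$, $j=\curl b$ and $J_*=\curl B_*$. By \eqref{mov},
\begin{align}
\p_t\om+v\cd\na\om-\De\om&=\Omega j_\theta+\tb\cd\na J_*+b\cd\na j,\label{om}\\
\p_tj=\De(v\cd B^\perp)&=\De(\Omega\varphi_\theta)-\De(v\cd\na\chi).\label{j}
\end{align}
Recall that $N=2k+1$. Put
$$\om_l=\De^l\om,\qquad j_l=\De^lj,\qquad H=\na\De^{k-1}j_\theta,\qquad W=\jx^{N-\si},$$
and
\begin{gather*}
E=\|(u,b)\|_{N,-\si},\qquad E_0=\|(u,b)\|,\qquad A=|v|_{2,-1}+\|u\|_{L^\infty}^2+|\tb|_{2,0}^2,\\
D_0=\|v\|_{N,-1-\si},\qquad D_1=\|v\|_{N+1,-1-\si},\\
D_2=\|\tb\|_{N-1,-m-\si}+\|j_\theta\|_{N-2,1-m-\si}.
\end{gather*}
By \eqref{low}, $\int_0^TA\,dt\lesssim1$ and $|b|_{2,m}\lesssim\cN$. By \eqref{int} and \eqref{v}, for every $\eta>0$,
\begin{equation}\label{lot}
D_0\le\eta D_1+C_\eta E_0,\qquad
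\|\tb\|_{N-2,-m-\si}+\|j_\theta\|_{N-3,1-m-\si}\le\eta D_2+C_\eta E_0 .
\end{equation}
Apply \eqref{ell} to $u$, $b$, $v$ and $\na^\perp\chi_\theta$. With \eqref{poin} and \eqref{lot}, this gives
\begin{equation}\label{equiv}
E\lesssim\|W\om_k\|+\|Wj_k\|+E_0,\qquad D_1\lesssim\|W\na\om_k\|+E_0,\qquad D_2\lesssim\|W\Omega H\|+E_0 .
\end{equation}
The computations below are justified by Lemma \ref{local} and the usual mollification.

\subsection{The highest derivatives}
Applying $\De^k$ to \eqref{om} and \eqref{j}, we get
\begin{align*}
\p_t\om_k+v\cd\na\om_k-\De\om_k&=B\cd\na j_k+f_1+f_2+f_3,\\
\p_tj_k+v\cd\na j_k&=B\cd\na\om_k+f_4+f_5,
\end{align*}
where
\begin{gather*}
f_1=[\De^k,\Omega]j_\theta+\De^k(\tb\cd\na J_*),\qquad f_2=[\De^k,b\cd\na]j,\qquad f_3=-[\De^k,v\cd\na]\om,\\
f_4=\p_\theta[\De^{k+1},\Omega]\tilde\varphi,\qquad
f_5=-\De^{k+1}(v\cd\na\chi)+v\cd\na j_k+\De^{k+1}v\cd\na\chi .
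\end{gather*}
Multiply the two equations by $W^2\om_k$ and $W^2j_k$. Since $B\cd\na W=\tb\cd\na W$, we obtain
$$\frac12\frac d{dt}\big(\|W\om_k\|^2+\|Wj_k\|^2\big)+\|W\na\om_k\|^2=\sum_{i=0}^5I_i .$$
Here $I_i$ is the contribution of $f_i$ for $i\ge1$, and
$$I_0=\int\Big(\tfrac12\De W^2\,\om_k^2+\tfrac12\,v\cd\na W^2\,(\om_k^2+j_k^2)-\tb\cd\na W^2\,\om_kj_k\Big)dx\lesssim D_0^2+AE^2 .$$

\emph{The linear terms.} By \eqref{A}, $\|\jx Wf_1\|\lesssim D_2$. Also $\|\jx^{-1}W\om_k\|\lesssim D_0$. In $I_4$ we integrate by parts once in $\theta$ and once in $x$:
$$I_4=\int H\cd\na\big(W^2[\De^{k+1},\Omega]\tilde\varphi\big)\,dx\lesssim\|W\Omega H\|\,\|\tilde\varphi\|_{N+1,-2-\si}.$$
By \eqref{poin} we conclude that
$$|I_1|+|I_4|\lesssim D_0D_2 .$$

\emph{The term $I_3$.} The function $f_3$ is a sum of products $\na^iu\,\na^{N+1-i}u$ with $1\le i\le N-1$. Lemma \ref{tri}, with $f=g=\na u$ and $p=q=0$, gives $|I_3|\lesssim\|\na u\|_{L^\infty}E^2\lesssim AE^2$.

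\emph{The term $I_2$.} The function $f_2$ is quadratic in $b$, and it vanishes when both arguments are circular. It is therefore a sum of products $\na^ib_1\na^{N+1-i}b_2$ with $1\le i\le N-1$. In each product one factor is $\tb$, and the other, which we call $b^\circ$, is $b$ or $\bar b$. When $i=1$ we integrate by parts once, removing a derivative from $b_2$. All the resulting terms are bounded by
$$\int\jx^{-2\si}|Z^i\tb||Z^lb^\circ||Z^n\na u|\,dx,\qquad i,l\le N-1,\quad i+l\le N+1,\quad n\le N .$$
Lemma \ref{tri} with $p=q=2$ gives
$$|I_2|\lesssim\big(|\tb|_{2,0}E+|b|_{2,m}\|\tb\|_{N-1,-m-\si}\big)D_1\lesssim A^{\frac12}ED_1+\cN D_1D_2 .$$

\emph{The term $I_5$.} Write $f_5=f_5(v,b)$. It is bilinear, it commutes with rotations, and it is a sum of products $\na^iv\,\na^{N+1-i}b$ with $1\le i\le N$. Lemma \ref{tri}, with $f=\na u$, $g=\tb$, $p=0$ and $q=1$, bounds the contribution of $f_5(v,\tb)$ by
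$$C\big(|\na u|_{0,0}E+|\tb|_{1,0}D_1\big)E .$$

The angular mean of $f_5(v,\bar b)$ is $f_5(\bar v,\bar b)=0$. So in its contribution we may replace $j_k$ by $\tilde j_k$. The products with $i=1$ contribute at most $CAE^2$. In the other products we integrate by parts once, removing a derivative from $\tilde j_k$. This leaves
$$\int\jx^{-2\si}|Z^i\na u||Z^l\bar b||Z^{N-1}\tb|\,dx,\qquad i,l\le N,\quad i+l\le N+1 .$$
By Lemma \ref{tri} with $p=q=1$, these integrals are bounded by $C|\na u|_{1,0}E^2+C|b|_{1,m}D_1D_2$. Hence
$$|I_5|\lesssim AE^2+A^{\frac12}ED_1+\cN D_1D_2 .$$

We collect these bounds and use \eqref{lot}, \eqref{equiv} and Young's inequality. For small $\eta$ and $\cN\le\eta$,
\begin{equation}\label{e1}
\frac d{dt}\big(\|W\om_k\|^2+\|Wj_k\|^2\big)+c_1D_1^2\le C\eta D_2^2+C_\eta(E_0^2+AE^2),
\end{equation}
where $c_1>0$ and $C$ do not depend on $\eta$.

\subsection{The magnetic dissipation}
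Apply $\na\De^{k-1}$ to \eqref{om}. This gives
$$\Omega H=\p_t\na\om_{k-1}-\na\om_k-f_6-f_7,$$
where
\begin{align*}
f_6&=[\na\De^{k-1},\Omega]j_\theta+\na\De^{k-1}(\tb\cd\na J_*),\\
f_7&=\na\De^{k-1}\big(\tb\cd\na j+\bar b\cd\na\tilde j-v\cd\na\om\big).
\end{align*}
The norm $\|Wf_6\|$ is bounded by the second quantity in \eqref{lot}. In $f_7$, consider first the term in which every derivative falls on $\tilde j$. Since $\bar b$ is circular,
$$|\bar b\cd\na\na^{N-2}\tilde j|\le\frac{|\bar b|}r\,|\p_\theta\na^{N-2}\tilde j|\lesssim\cN\Omega\big(|\na^{N-2}j_\theta|+|\na^{N-2}\tilde j|\big).$$
The other terms are covered by Lemma \ref{tri} with $n=N$. We take $(p,q)=(0,2)$ for $\tb\cd\na j$, $(p,q)=(1,1)$ for the rest of $\bar b\cd\na\tilde j$, and $(p,q)=(0,0)$ for $u\cd\na\om$. Also $|\dot c|\lesssim\|u\|_{L^\infty}$. The result is
$$\|Wf_7\|\lesssim\cN D_2+A^{\frac12}E .$$

Define the cross term
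$$K=\int W^2\Omega\,H\cd\na\om_{k-1}\,dx .$$
Counting weights, we find $|K|\lesssim\|b\|_{N,-\si}\|u\|_{N-1,1-m-\si}\lesssim E^2$, since $m\ge1$. By \eqref{j} and two integrations by parts,
\begin{align*}
\Big|\int W^2\Omega\,\p_tH\cd\na\om_{k-1}\,dx\Big|
&=\Big|\int\p_\theta\dv(W^2\Omega\na\om_{k-1})\,\De^k(v\cd B^\perp)\,dx\Big|\\
&\lesssim D_1\|v\cd B^\perp\|_{N-1,1-m-\si}.
\end{align*}
By \eqref{A} and Lemma \ref{tri}, and again because $m\ge1$,
$$\|v\cd B^\perp\|_{N-1,1-m-\si}\lesssim\|v\|_{N-1,1-2m-\si}+\|v\|_{L^\infty}E\lesssim D_1+A^{\frac12}E .$$
Now multiply the equation for $\Omega H$ by $W^2\Omega H$ and integrate. For small $\cN$, \eqref{lot} and \eqref{equiv} yield
\begin{equation}\label{e2}
c_2D_2^2-\frac{dK}{dt}\le C\big(D_1^2+E_0^2+AE^2\big),\qquad c_2>0 .
\end{equation}

We add $\gamma$ times \eqref{e2} to \eqref{e1}. First choose $\gamma$ so small that $\gamma C\le c_1$ and
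$$\gamma|K|\le\tfrac12\big(\|W\om_k\|^2+\|Wj_k\|^2\big)+E_0^2 .$$
Then choose $\eta$ with $C\eta\le\gamma c_2$. After integration in time,
$$E(t)^2\lesssim\ep^2+\jt\sup_{[0,t]}E_0^2+\int_0^tAE^2\,d\tau .$$
By \eqref{d1}, $E_0\lesssim\delta$. Gronwall's inequality proves \eqref{top}.

\section{The estimates on $v$ and $b$ and proof of \eqref{claim}}\label{s6}

For $t\le1$, every term of $\cN$ except the last is $O(\delta)$, by \eqref{d1} and \eqref{top}. For $t\ge1$, the first three terms are $O(\delta)$, by \eqref{top}, \eqref{d1} and \eqref{d2}. We now estimate the remaining three.

\subsection{The estimate of $\|v\|_{6,-1-\si}$}
Let $t\ge1$. By \eqref{v} and \eqref{d2}, $\|v\|_{0,-1-\si/2}\lesssim\delta t^{-1}$. We interpolate with the second bound in \eqref{d2}, taking $\vartheta=\frac\si{2m}$:
$$\|v\|_{0,-1-\si}\lesssim\delta t^{-1-2\mu}.$$
By \eqref{top} and \eqref{v}, $\|v\|_{N,-1-\si}\lesssim\delta t^{1/2}$. A second interpolation, with $\vartheta=6/N\le\mu/2$, gives
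\begin{equation}\label{v6}
\|v\|_{6,-1-\si}\lesssim\delta\jt^{-1-\mu}.
\end{equation}

\subsection{The estimate of $\|b\|_{5,m-\si}$}
We have $\p_tb=\na^\perp(v\cd B_*^\perp+v\cd b^\perp)$. By \eqref{A} and \eqref{prod},
$$\|\p_tb\|_{5,m-\si}\lesssim\|v\|_{6,-1-\si}\big(1+\|b\|_{6,m-1}\big).$$
Let $\vartheta=1/(N-5)$. Then $\vartheta\le\mu$ and $\vartheta m\le\frac34$, so \eqref{int} gives
$$\|b\|_{6,m-1}\lesssim\|b\|_{5,m-\si}^{1-\vartheta}\|b\|_{N,-\si}^\vartheta\lesssim\cN\jt^{\frac\mu2}.$$
By \eqref{v6}, $\|\p_tb\|_{5,m-\si}\lesssim\delta\jt^{-1-\mu/2}$. We integrate in time and use \eqref{b0}:
\begin{equation}\label{b5}
\|b\|_{5,m-\si}\lesssim\delta .
\end{equation}

\subsection{The estimate of $\|\tb\|_{5,-\si}$}
Let $t\ge1$. By \eqref{Qb}, parts (2) and (4) of Lemma \ref{form}, \eqref{poin} and \eqref{d2},
$$\|\tb\|_{0,-\si}^2\lesssim Q(g,\jx^{-2\si}g)\le[g]_*\,[\jx^{-2\si}g]\lesssim\delta t^{-1}\|\tb\|_{1,m-2\si}.$$
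Interpolating between \eqref{b5} and \eqref{d1} with $\vartheta=\si/m$, we get $\|\tb\|_{1,m-2\si}\lesssim\delta t^{-\si/(2m)}$. Therefore
$$\|\tb\|_{0,-\si}\lesssim\delta t^{-\frac12-2\kappa}.$$
A last interpolation with \eqref{top}, with $\vartheta=5/N\le\kappa/2$, gives
\begin{equation}\label{bt}
\|\tb\|_{5,-\si}\lesssim\delta\jt^{-\frac12-\kappa}.
\end{equation}

\subsection{Proof of \eqref{claim}}
By \eqref{v6}, \eqref{b5} and \eqref{bt}, all six terms of $\cN$ are bounded by $C\delta=C(\ep+\cN^2)$. \qed

\section{Optimality of the decay rate}\label{s7}

\begin{proof}[Proof of Theorem \ref{t2}]
In this proof the constants may depend on the solution. Suppose that the quantity in the theorem is bounded for some $\alpha>0$. We may assume $\alpha<\kappa$. We shall show that the initial flux then has extra spatial decay.

Use Sections \ref{s3} and \ref{s4} with $T=\infty$, that is, with $B_\infty=\Lambda x^\perp$. Then $\|U(t)\|_{\cH}\lesssim\jt^{-1/2-\alpha}$. Start \eqref{duh} at time $t/2$. For $t\ge2$, \eqref{l0}, \eqref{l2} and \eqref{FG} give
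$$\|\na u(t)\|\lesssim t^{-1-\alpha}+t^{-1-\kappa}\log t\lesssim t^{-1-\alpha}.$$

Let $\Pi$ be the projection onto the angular modes $\pm2$. Since $\Pi(\dot c\cd e_r)=0$,
$$\p_t\Pi g=-\Pi(u\cd e_r)+\Pi G .$$
Poincar\'e's inequality on circles gives $\|r^{-1}\Pi(u\cd e_r)\|\lesssim\|\na u\|$. By \eqref{FG}, $\|r^{-1}G\|_{L^2(r>1)}\lesssim\jt^{-1-\kappa}$. Moreover $g(t)\to0$ locally in $L^2$. Integrating from $t$ to $\infty$, we obtain
$$\|r^{-1}\Pi g(t)\|_{L^2(r>1)}\lesssim t^{-\alpha}.$$
On the other hand, for $R\ge1$ and at all times,
$$\|r^{-1}\p_t\Pi g\|_{L^2(r>R)}\lesssim R^{-1}\|u\|+R^{-1+\si}\|v\|_{L^\infty}\|d\|_{0,m-\si}\lesssim R^{-\frac34}.$$
We integrate this from $0$ to $t=R^{1/2}$ and combine the two bounds. For large $R$,
$$\|r^{-1}\Pi g(0)\|_{L^2(r>R)}\lesssim R^{-\frac\alpha2}.$$
Since $r\beta\approx r^{1-m}$ for $r\ge1$, it follows that $\Pi\psi(0)\in H^0_{m-1+\alpha/4}$.

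Here $\psi(0)=\psi_0(\cd+c(0))$. By Taylor's formula and \eqref{data}, $\psi(0)-\psi_0$ is the sum of $\Omega\,c(0)\cd x$, a term $O(\jx^{-m-1})$ and an element of $H^0_m$. The first of these is annihilated by $\Pi$. Hence
\begin{equation}\label{extra}
\Pi\psi_0\in H^0_{m-1+1/n}\quad\text{for some integer }n\ge1 .
\end{equation}

For integers $n,M\ge1$, the data with $\|\Pi\psi_0\|_{0,m-1+1/n}\le M$ form a closed set. This set has empty interior. Indeed, let $\chi$ be smooth and equal to $r^{-m}(\log r)^{-1}\cos2\theta$ for $r\ge2$. Then $\na^\perp\chi\in H^N_m$, while $\chi\notin H^0_{m-1+1/n}$ for every $n$. So the data satisfying \eqref{extra} form a meagre set.
\end{proof}

\appendix
\section{}

Here we prove the lemmas of Section \ref{s2}.

\begin{proof}[Proof of Lemmas \ref{basic} and \ref{tri}]
Let $A_0=\mathbb D$ and $A_\nu=\{2^{\nu-1}\le r<2^\nu\}$ for $\nu\ge1$. Let $f_\nu(x)=f(2^\nu x)$ on $2^{-\nu}A_\nu$, which is a fixed disc or annulus. Then
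$$\|f\|_{n,s}^2\approx\sum_\nu2^{2\nu(s+1)}\|f_\nu\|_{H^n}^2,\qquad |f|_{n,s}\approx\sup_\nu2^{\nu s}\|f_\nu\|_{W^{n,\infty}} .$$
So \eqref{prod} follows from Sobolev's inequality and the algebra property of $H^n$. Likewise \eqref{int} follows from interpolation on a fixed domain and H\"older's inequality in $\nu$. Estimate \eqref{hardy} is the one-dimensional Hardy inequality on $r\ge1$. For \eqref{ell}, use $\De f=\na^\perp\curl f$ and the interior estimate for a power of $\De$ on slightly enlarged dom ains.

Under the hypotheses of Lemma \ref{tri}, on a fixed smooth bounded domain,
$$\|\na^if\,\na^lg\|_{L^2}\lesssim\|f\|_{W^{p,\infty}}\|g\|_{H^{n-p}}+\|g\|_{W^{q,\infty}}\|f\|_{H^{n-q}} .$$
This is obvious if $i\le p$ or $l\le q$. Otherwise it is the Gagliardo--Nirenberg--Moser product inequality for $\na^pf$ and $\na^qg$. Apply it to $f_\nu$ and $g_\nu$, distribute the factor $2^{\nu s}$ separately in the two terms, and sum by the Cauchy--Schwarz inequality.
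\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
We work in the fixed frame. Existence, uniqueness and continuation in $H^N$ follow from the standard energy method, as in \cite{FMRR}. The field $B_*$ adds only linear terms with smooth bounded coefficients, and their principal parts cancel in the energy identity.

For the weights, let $z=\jx/\langle\nu x\rangle$ with $0<\nu<1$. Then $z$ is bounded, $1\le z\le\jx$, and $|\na z|\le2$. So $\R^2$ is covered, with bounded overlap, by discs on which $z$ is comparable to the radius. Consequently \eqref{ell} and Lemma \ref{tri} hold with $z$ in place of $\jx$, uniformly in $\nu$.

Let $Y=\sum_{n=1}^N\|z^n\na^{n-1}(\om,j)\|^2$. In the energy identity for the vorticity and the current, the highest-order terms leave only derivatives of the weight. Lemma \ref{tri} bounds the commutators. We get
$$\frac{dY}{dt}+\sum_{n=1}^N\|z^n\na^n\om\|^2\lesssim\big(1+\|(u,b)\|_{W^{1,\infty}}\big)\big(Y+\|(u,b)\|^2\big).$$
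Letting $\nu\to0$, we obtain $(u,b)\in L^\infty_tH^N_0$ and $\na u\in L^2_tH^N_0$ on compact intervals.

Next, $b$ solves the linear transport equation
$$\p_tb+u\cd\na b=b\cd\na u+\na^\perp(u\cd B_*^\perp).$$
Here $|u|_{6,0}$ is bounded, and the source is bounded in $H^5_m$. Hence $b\in L^\infty_tH^5_m$. These bounds and the continuity in $H^N$ give continuity in the spaces whose weight is smaller by $\si$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lc}]
In the moving frame, \eqref{centre} says that $\int\psi\na\varrho\,dx=0$. The derivative of this integral with respect to $c$ is the matrix $M=\int\na\varrho\otimes\na\psi\,dx$. When $b=0$,
$$M=\frac12\Big(\int\varrho'\,r\Omega\,dx\Big)I,$$
which is invertible. So $M^{-1}$ is bounded when $\|b\|_{L^2(\mathbb D)}$ is small, and the implicit function theorem gives $c(t)$.

Differentiating in time and using \eqref{mov}, we get $\int(v\cd\na\psi)\na\varrho\,dx=0$. That is,
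$$M(\dot c-a)=\int\big((u-a)\cd\na\psi\big)\na\varrho\,dx\qquad\text{for every }a\in\R^2 .$$
This bounds $\dot c-a$. Then \eqref{v} follows from \eqref{hardy} and Poincar\'e's inequality, because constants belong to $H^0_{-1-s}$.

Finally, $B_*(\cd+c)-B_*-c\cd\na B_*=O(|c|^2\jx^{-m-2})$ and $c\cd\na B_*=O(|c|\jx^{-m-1})$, with the corresponding bounds for all derivatives. This proves \eqref{b0}.
\end{proof}

\end{document}
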